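# Lidskii's theorem and the conjectures of Rothschild and of Helffer–Robert–Wang

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a sub-Laplacian on a Carnot group is analytic hypoelliptic only if the group is abelian or a Métivier group. This settles a conjecture of Rothschild and completes the classification. We also prove the Helffer–Robert–Wang conjecture that the pencil $-\Delta+(P(x)-z)^2$ has eigenvalues in every dimension, and we find the exact order of growth of their counting function. Both results follow from Lidskii's theorem and one trace formula.

## 1. Introduction

### 1.1. Analytic hypoellipticity on Carnot groups

Let $G$ be a Carnot group, with stratified Lie algebra $\mathfrak g=\mathfrak g_1\oplus\mathfrak g_2\oplus\cdots$, and let $N=\dim\mathfrak g_1$. Let $\mathcal U_m$ be the space of complex left-invariant differential operators homogeneous of degree $m$. A *sub-Laplacian* is an operator $-\sum X_j^2\in\mathcal U_2$, where $(X_j)$ is a basis of $\mathfrak g_1$.

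For $\mu\in\mathfrak g_2^*$ define a form on $\mathfrak g_1$ by $\omega_\mu(X,X')=\mu([X,X'])$. One calls $G$ a *Métivier group* if it has step two and $\omega_\mu$ is nondegenerate for every $\mu\ne0$. The following results are known.

* On a Métivier group every sub-Laplacian is analytic hypoelliptic (Métivier [16]).
* In step two the converse holds (Helffer [11]). By passing to a quotient, analytic hypoellipticity fails whenever the maximal step-two quotient of a nonabelian $G$ is not Métivier.
* It also fails on the Engel group (Helffer [11], Pham The Lai–Robert [18]). Christ [5] obtained further nonexistence results in higher step, in cases that reduce to ordinary differential equations.

Rothschild [19] conjectured that no nonabelian, non-Métivier Carnot group has an analytic hypoelliptic sub-Laplacian. Garofalo and Rotz [10] record the conjecture in this form as open.

The case left by Helffer's theorem consists of the groups of step at least three with Métivier quotient. The complex Engel group, viewed as a real group, is an example. For another, put $S=\operatorname{diag}(1,1,-2)$, $\mathfrak g_1=\mathbb R^3\oplus\mathbb RY$, $\mathfrak g_2=\mathbb R^3$, $\mathfrak g_3=\mathbb RZ$, with nonzero brackets
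$$[x,x']=S(x\times x'),\qquad [x,Y]=Sx,\qquad [x,w]=(x\cdot w)Z\quad(w\in\mathfrak g_2).$$
The associated spectral problem is three-dimensional, has a magnetic field, and is not globally elliptic.

**Theorem A.** *Let $G$ be a Carnot group that is neither abelian nor Métivier, and let $L\in\mathcal U_2$. Then $LU=0$ has a smooth solution near the identity whose germ belongs to no Gevrey class of order less than $2$. If the step-two quotient of $G$ is Métivier, $2$ can be replaced by $3$.*

*Consequently, a sub-Laplacian on a Carnot group is analytic hypoelliptic if and only if the group is abelian or Métivier.*

**Theorem B.** *For the same groups and any $m\ge1$, such a solution exists for all $L\in\mathcal U_m$ outside a nowhere dense set. It exists for all $L\in\mathcal U_m$ if $\dim\mathfrak g_2\ge N$ or $N=2$.*

The case $N=2$ is included for completeness; compare [5]. We do not decide whether the exceptional set is always empty when $m>2$.

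### 1.2. A nonlinear eigenvalue problem

Let $P$ be a real polynomial on $\mathbb R^d$ of degree $\nu\ge2$, whose leading part $P_\nu$ is positive away from $0$. Call $z\in\mathbb C$ an *eigenvalue* if
$$\bigl(-\Delta+(P(x)-z)^2\bigr)v=0\quad\text{for some }0\neq v\in\mathcal S(\mathbb R^d).$$
Let $\mathcal N(R)$ count the eigenvalues with $|z|\le R$, with algebraic multiplicity, and put $\rho=d(1+1/\nu)$.

Helffer, Robert and Wang [13] conjectured that eigenvalues exist for every $d$; see also Chanillo–Helffer–Laptev [4]. They proved this for even $d$. The case $d=1$ goes back to [18].

Aboud and Robert [2] proved existence for $d=3$, and for classes of polynomials when $d=5,7$. They also showed that $\mathcal N(R)=O(R^\rho)$, with a matching lower bound for even $d$. In the odd cases just listed, their lower bounds have exponent $(d-2)(1+1/\nu)-\varepsilon$ for $d=3$ and $(d-4)(1+1/\nu)-\varepsilon$ for $d=5,7$. The 2024 paper [1] reports the same state of the conjecture.

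**Theorem C.** *For every $d\ge1$ and every such $P$ there are $c,C>0$ with*
$$cR^{\rho}\le\mathcal N(R)\le CR^{\rho}\qquad\text{for all large }R.$$

### 1.3. Method

We use the scheme of Hitrik, Krupchyk, Ola and Päivärinta [14], who build on [2, 4, 13]. One linearizes an operator pencil, shows that a power of the linearization has nonzero trace, and applies Lidskii's theorem. The genericity statement in Theorem B is also modelled on [14].

The difficulty is to show that a trace is nonzero. We regard the trace as a function of the point at which the pencil is linearized, and compute its *Fourier transform* in that variable by Kirillov's character formula. Near the origin this transform is governed by an explicit Euclidean kernel, which for second-order operators never vanishes.

## 2. Preliminaries

Throughout, $G$ is nonabelian, so $N\ge2$. We identify $G$ with $\mathfrak g$ by the exponential map. Write $\mathfrak g'=[\mathfrak g,\mathfrak g]$, $\mathcal U=\bigoplus\mathcal U_m$ and $\langle t\rangle=(1+|t|^2)^{1/2}$. Let $\delta_r$ be the dilations and $Q$ the homogeneous dimension. For $f\in\mathcal S(G)$ and a unitary representation $\sigma$, put
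$$f_r=r^{-Q}f\circ\delta_{1/r},\qquad \sigma(f)=\int f(g)\sigma(g)\,dg,\qquad f^\flat(y)=\int_{\mathfrak g'}f(y+w)\,dw\quad(y\in\mathfrak g_1).$$
Our Fourier convention is $\hat\psi(\eta)=\int\psi(y)e^{i\eta(y)}dy$. The Schatten classes are denoted $\mathcal C^q$.

If $B\in\mathcal U_k$, integration by parts gives $f',f''\in\mathcal S(G)$, independent of $\sigma$ and $r$, such that on smooth vectors
$$\sigma(B)\sigma(f_r)=r^{-k}\sigma(f'_r),\qquad \sigma(f_r)\sigma(B)=r^{-k}\sigma(f''_r).\tag{2.1}$$

Extend each $\lambda\in\mathfrak g_1^*\otimes\mathbb C$ by zero on $\mathfrak g'$. Then $e^{i\lambda}$ is a character of $G$, and $X\mapsto X+i\lambda(X)$ extends to an automorphism $B\mapsto B^\lambda$ of $\mathcal U$. Put $\sigma_\lambda=e^{i\lambda}\sigma$, so that $\sigma_\lambda(B)=\sigma(B^\lambda)$.

The *symbol* $p_B(\eta)$, for $\eta\in\mathfrak g_1^*$, is the image of $B$ in the representation $e^{i\eta}$. An operator $L\in\mathcal U_m$ is *Rockland* if $\sigma(L)$ is injective on smooth vectors for every nontrivial irreducible unitary $\sigma$. Its symbol is then *elliptic*, meaning that it has no real zero other than $0$.

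We use the following published results.

**(F1)** An operator $L\in\mathcal U_m$ is hypoelliptic if and only if it is Rockland. In that case, for each $B\in\mathcal U_m$ there is $C$ such that $\|\sigma(B)v\|\le C\|\sigma(L)v\|$ for all irreducible unitary $\sigma$ and all smooth vectors $v$ (Helffer–Nourrigat [12]).

**(F2)** Let $\mathcal R\in\mathcal U_k$ be positive and Rockland. There is $h\in\mathcal S(G)$ such that, for every irreducible unitary $\sigma$, the operator $\sigma(\mathcal R)$ is essentially self-adjoint on smooth vectors and $e^{-r^k\sigma(\mathcal R)}=\sigma(h_r)$ ([9, Theorem 4.25], [8, §§4.1–4.2], [7]).

**(F3)** On a group of step two, a homogeneous left-invariant operator is hypoelliptic if and only if its adjoint is (Miller [17]).

**(F4)** The trace of a trace class operator is the sum of its eigenvalues, counted with algebraic multiplicity (Lidskii; see [21]).

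### The Euclidean kernel

Let $p$ be an elliptic homogeneous polynomial of degree $m\ge1$ on $\mathfrak g_1^*$. Define a $\mathfrak g_1\otimes\mathbb C$-valued distribution $\kappa_p$ on $\mathfrak g_1$ by
$$\widehat{\xi(\kappa_p)}=\partial_\xi p/p\qquad(\xi\in\mathfrak g_1^*).$$
It is homogeneous of degree $1-N$. It is real analytic away from $0$, because its Fourier transform is homogeneous and analytic away from $0$ [15, §8.4].

For $\psi\in\mathcal S(\mathfrak g_1)$ we have the implication
$$\int_0^\infty\hat\psi(r\eta)\,dr=\frac{\partial_\xi p(\eta)}{p(\eta)}\quad\Longrightarrow\quad \xi(\kappa_p(y))=\int_0^\infty r^{-N}\psi(y/r)\,dr.\tag{2.2}$$
This follows from Fubini's theorem: the integrals of the absolute values are $O(|\eta|^{-1})$ and $O(|y|^{1-N})$, and both are locally integrable.

**Lemma 2.1.** *Fix $y_0\in\mathfrak g_1\setminus\{0\}$.*

1. *If $m=2$ or $N=2$, then $\kappa_p(y_0)\ne0$.*
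2. *The kernel $\kappa_p$ is not identically zero away from $0$. The condition $\kappa_p(y_0)\neq0$ is open and dense among elliptic $p$ of degree $m$.*

*Proof.* (1) Suppose first that $p(\eta)=A\eta\cdot\eta$ with $A$ symmetric and $\operatorname{Re}A>0$. Apply (2.2) with $\hat\psi=-2\partial_\xi e^{-p}$. The Gaussian integral gives
$$\kappa_p(y)=c_N(\det A)^{-1/2}(A^{-1}y\cdot y)^{-N/2}\,y,\qquad c_N\ne0.\tag{2.3}$$
If $N\ge3$, two real quadratic forms without a common nontrivial zero have a positive definite linear combination [3]. So every elliptic quadratic $p$ is a constant multiple of one of the above form.

If $N=2$, choose coordinates with $y_0=(0,1)$ and write $p=c\prod_j(\eta_1-a_j\eta_2)$, with $a_j\notin\mathbb R$. The Cauchy kernel $\operatorname{sgn}(\operatorname{Im}a)/(2\pi(y_2+ay_1))$ has Fourier transform $(\eta_1-a\eta_2)^{-1}$. Hence the second component of $\kappa_p(y_0)$ is $-\frac1{2\pi}\sum_j a_j\operatorname{sgn}(\operatorname{Im}a_j)$, which has negative imaginary part.

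(2) Since $dp/p$ is not a polynomial, $\kappa_p$ is not supported at $0$. By analyticity its zero set has empty interior. For $A\in GL(\mathfrak g_1)$ and $p_A(\eta)=p(\eta\circ A)$ we have
$$\kappa_{p_A}(y_0)=|\det A|^{-1}A\kappa_p(A^{-1}y_0).$$
Taking $A$ near the identity proves density.

For openness, apply (2.2) with $\hat\psi=\chi(|\eta|)\partial_\xi p/p$, where $\chi\in C_c^\infty(0,\infty)$ and $\int\chi(r)\,dr/r=1$. This shows that $\kappa_p(y_0)$ is continuous in $p$. ∎

## 3. The trace formula

In this section $\mathfrak g$ has step $s\ge2$, and we assume the following structure.

**(S)** We have $\mathfrak g_1=V\oplus W$, and the ideal $\mathfrak a=W\oplus\mathfrak g'$ is abelian. There are $\ell\in\mathfrak a^*$ and $Z\in\mathfrak g_s$ such that $\ell(Z)=1$ and $\ell([x,\mathfrak a])\ne\{0\}$ for all $x\in V\setminus\{0\}$.

Thus $\mathfrak a$ is a polarization for $\ell$, extended by zero on $V$. Let $\pi$ be right translation on functions satisfying $F(\exp Y\cdot g)=e^{i\ell(Y)}F(g)$ for $Y\in\mathfrak a$. We realize it on $L^2=L^2(V)$ by restriction to $\exp V$. Each $\pi(g)$ is a translation times a unimodular factor whose phase is polynomial in $(g,x)$.

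By Kirillov theory [6, §§2.2, 4.1, 4.2]:

* $\pi$ is irreducible, and its space of smooth vectors is $\mathcal S=\mathcal S(V)$;
* $\pi(\mathcal U)$ consists of all differential operators with polynomial coefficients;
* $\pi(f)$ has a Schwartz kernel for $f\in\mathcal S(G)$.

Differential operators act on $L^2$ in the sense of distributions. Put $\ell_x=\ell\circ e^{\operatorname{ad}x}$. For $Y\in\mathfrak a$, the operator $\pi(Y)$ is multiplication by $i\ell_x(Y)$. In particular $\pi_\lambda(Z)=i$.

The kernel of $\pi(f)$ is $\int_{\mathfrak a}f(\exp(-x)\exp Y\exp x')e^{i\ell(Y)}dY$. Replacing $f$ by $e^{i\lambda}f$ and integrating over the diagonal gives, for real $\lambda$,
$$\operatorname{tr}\pi_\lambda(f)=\int_V\int_{\mathfrak a}f(Y)e^{i(\ell_x+\lambda)(Y)}\,dY\,dx.\tag{3.1}$$

**Lemma 3.1.** *There is an integer $b$ such that, for all $f\in\mathcal S(G)$, $k\ge0$, $r>0$ and real $\lambda$,*
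$$\|\pi_\lambda(f_r)\|_{\mathcal C^1}\le C_{f,k}\langle\lambda\rangle^br^{-b}(1+r)^{-k}.$$

*Proof.* The operator $H=(|x|^2-\Delta)^{\dim V+1}$ has a trace class inverse. Write $H=\pi(D)$ with $D\in\bigoplus_{j\le b}\mathcal U_j$. Then $H=\pi_\lambda(D^{-\lambda}(-iZ)^l)$ for every $l\ge0$. By (2.1),
$$\|H\pi_\lambda(f_r)\|\le C\langle\lambda\rangle^br^{-sl}\max(1,r^{-b}).$$
Take $l=0$ for $r\le1$, and $l$ large for $r\ge1$. ∎

Fix a Rockland operator $L\in\mathcal U_m$ with symbol $p$, and put $q=b+1$. Call a real $\lambda$ *regular* if $\pi_\lambda(L^*)$ is injective on $\mathcal S$.

**Lemma 3.2.** *Let $B\in\mathcal U_{m-j}$, where $1\le j\le m$. There is $\phi\in\mathcal S(G)$ such that*
$$\int_0^\infty r^{j-1}\widehat{\phi^\flat}(r\eta)\,dr=\frac{p_B(\eta)}{p(\eta)}\qquad(\eta\neq0),$$
*and such that $E^B_\lambda=\int_0^\infty r^{j-1}\pi_\lambda(\phi_r)\,dr$ belongs to $\mathcal C^q$ for real $\lambda$. If $\lambda$ is regular, then $\pi_\lambda(L)E_\lambda^B=\pi_\lambda(B)$ on $L^2$.*

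*Proof.* Apply (F2) to $L^*L$. By (2.1) there is $\phi\in\mathcal S(G)$ such that, for every irreducible unitary $\sigma$,
$$r^{j-1}\sigma(\phi_r)=2m\,r^{2m-1}e^{-r^{2m}\sigma(L^*L)}\sigma(L^*B).\tag{3.2}$$
Taking $\sigma=e^{i\eta}$ and integrating gives the first formula.

Interpolating between Lemma 3.1 and $\|\pi_\lambda(\phi_r)\|\le\|\phi\|_{L^1}$ gives $\|\pi_\lambda(\phi_r)\|_{\mathcal C^q}\le Cr^{-b/q}(1+r)^{-k}$ for every $k$. Hence the integral defining $E_\lambda^B$ converges in $\mathcal C^q$.

Let $v\in\mathcal S$. For $r\le1$ the vectors $\pi_\lambda(\phi_r)v=\int\phi(g)\pi_\lambda(\delta_rg)v\,dg$ are bounded in $\mathcal S$. As $r\to\infty$ they decay rapidly in $\mathcal S$, by the argument of Lemma 3.1 with $D\in\mathcal U$ arbitrary. Thus $E^B_\lambda v\in\mathcal S$.

By Lemma 3.1, $e^{-t\pi_\lambda(L^*L)}\to0$ as $t\to\infty$. Integrating (3.2) therefore gives
$$\pi_\lambda(L^*)\bigl(\pi_\lambda(L)E^B_\lambda v-\pi_\lambda(B)v\bigr)=0.$$
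For regular $\lambda$ the bracket vanishes. The identity extends to $v\in L^2$ by continuity into $\mathcal S'$. ∎

Fix $\xi\in\mathfrak g_1^*$ and expand
$$L^{z\xi}=L+\sum_{j=1}^mz^jL_j,\qquad L_j\in\mathcal U_{m-j}.$$
From now on $\phi$ denotes the function given by Lemma 3.2 for $B=L_1$. Since $p_{L_1}=\partial_\xi p$, formula (2.2) gives
$$\int_0^\infty r^{-N}\phi^\flat(y/r)\,dr=\xi(\kappa_p(y)).\tag{3.3}$$

Fix $n\ge mq$. We have $\partial_\xi^k\pi_\lambda(\phi_r)=r^k\pi_\lambda(((i\xi)^k\phi)_r)$, where $\partial_\xi$ acts on $\lambda$. By Lemma 3.1 we may differentiate under the integral and define
$$T(\lambda):=\operatorname{tr}\partial_\xi^nE_\lambda^{L_1}=\int_0^\infty\operatorname{tr}\pi_\lambda\bigl((i\xi)^n\phi_r\bigr)\,dr.\tag{3.4}$$
The integral of the absolute value is $O(\langle\lambda\rangle^b)$.

For regular $\lambda$, put $L(z)=\pi_{\lambda+z\xi}(L)$, $B_j=E_\lambda^{L_j}$ and $M(z)=I+\sum_jz^jB_j$. By Lemma 3.2,
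$$L(0)M(z)=L(z),\qquad L(0)M'(z)=\pi_{\lambda+z\xi}(L_1)\qquad\text{on }L^2.\tag{3.5}$$
Define the linearization $\mathcal D$ on $(L^2)^m$ by
$$\mathcal D(u_1,\dots,u_m)=\Bigl(-\sum_jB_ju_j,\ u_1,\dots,u_{m-1}\Bigr).$$
It is a nilpotent shift plus an element of $\mathcal C^q$. Hence $\mathcal D^m\in\mathcal C^q$, and $\mathcal D^n$ is of trace class. Let $(z_k)$ list the reciprocals of the nonzero eigenvalues of $\mathcal D$, with algebraic multiplicity.

**Proposition 3.3.** *Assume that $\pi_\lambda(L)$ is injective on $L^2$ for every real $\lambda$, and that some real $\lambda$ is regular. Then every real $\lambda$ is regular. For each of them, the $z_k$ are exactly the points where $L(z)$ has a nonzero kernel in $L^2$, and*
$$T(\lambda+z\xi)=-n!\sum_k(z_k-z)^{-n-1}\qquad(z\in\mathbb R).\tag{3.6}$$

*Proof.* Let $\lambda$ be regular. By (3.5), $\ker M(z)=\ker L(z)$. For real $z$, the operator $M(z)$ is then an injective compact perturbation of $I$, so it is invertible.

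Lemma 3.2 with $B=1$ gives $L^2\subset L(0)L^2=L(z)L^2$ for real $z$. If $v\in\mathcal S$ and $\pi_{\lambda+z\xi}(L^*)v=0$, write $v=L(z)u$ with $u\in L^2$. Then $\|v\|^2=\langle u,\pi_{\lambda+z\xi}(L^*)v\rangle=0$. This argument applies to every direction $\xi$, so all real points are regular.

Now (3.5), Lemma 3.2 and the injectivity of $L(0)$ give
$$E^{L_1}_{\lambda+z\xi}=M(z)^{-1}M'(z)\qquad(z\in\mathbb R).$$

The kernel of $I-z\mathcal D$ consists of the vectors $(u,zu,\dots,z^{m-1}u)$ with $M(z)u=0$. This identifies the $z_k$. When $M(z)$ is invertible, solving $(I-z\mathcal D)u=f$ shows that the $l$-th diagonal entry of $(I-z\mathcal D)^{-1}$ is
$$I-M(z)^{-1}\sum_{j\ge l}z^jB_j.$$
Therefore the diagonal entries of $\mathcal D(I-z\mathcal D)^{-1}$ sum to $-M(z)^{-1}M'(z)$. Differentiating $n$ times and taking traces gives
$$T(\lambda+z\xi)=-n!\operatorname{tr}\bigl(\mathcal D^{n+1}(I-z\mathcal D)^{-n-1}\bigr).$$
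Lidskii's theorem and spectral mapping yield (3.6). ∎

## 4. Eigenvalues on non-Métivier groups

### 4.1. Two models

Let $G$ be neither abelian nor Métivier. We replace $\mathfrak g$ by a graded quotient that has the same first layer and satisfies (S). This does not change the symbol of an operator. In both cases below, $\ell$ is the coefficient of $Z$, and we single out a nonzero subspace $K\subset W$.

**Case I: some $\omega=\omega_\mu$ with $\mu\ne0$ is degenerate.** Divide by $\ker\mu\oplus\mathfrak g_3\oplus\cdots$. Then $\mathfrak g=\mathfrak g_1\oplus\mathbb RZ$ and $[X,X']=\omega(X,X')Z$.

Let $K=\ker\omega$, let $W=K\oplus W'$ be maximal isotropic, and let $V$ be a complement of $W$. The form $\omega$ pairs $V$ and $W'$ perfectly. So (S) holds with $s=2$, and
$$\ell_x(y+y'+tZ)=t+\omega(x,y')\qquad(y\in K,\ y'\in W').\tag{4.1}$$

**Case II: every $\omega_\mu$ with $\mu\neq0$ is nondegenerate.** Then $\mathfrak g_3\ne0$. Divide by $\mathfrak g_4\oplus\cdots$ and by a hyperplane in $\mathfrak g_3$. Then divide by the central elements of $\mathfrak g_2$.

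Now $\mathfrak g_3=\mathbb RZ$, and no nonzero element of $\mathfrak g_2$ commutes with $\mathfrak g_1$. The forms $\omega_\mu$ of the quotient are among the original ones. Their nondegeneracy means that
$$[y,\mathfrak g_1]=\mathfrak g_2\qquad\text{for all }y\in\mathfrak g_1\setminus\{0\}.\tag{4.2}$$
Since $[y,y]=0$, this forces $\dim\mathfrak g_2<N$. Therefore
$$K=\{y\in\mathfrak g_1:[y,\mathfrak g_2]=0\}$$
has dimension $N-\dim\mathfrak g_2>0$.

By the Jacobi identity $[K,K]$ commutes with $\mathfrak g_1$, so $[K,K]=0$. Take $W=K$, $W'=0$ and any complement $V$. The pairing $x\cdot w:=\ell([x,w])$ of $V$ with $\mathfrak g_2$ is perfect. Thus (S) holds with $s=3$, and
$$\ell_x(y+w+tZ)=t+x\cdot w+\tfrac12\beta_y(x,x),\qquad \beta_y(x,x'):=x\cdot[x',y].\tag{4.3}$$
The form $\beta_y$ is symmetric by the Jacobi identity. For $y\in K\setminus\{0\}$ it is *nondegenerate*, since $[V,y]=\mathfrak g_2$ by (4.2) and $[K,K]=0$.

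For the rest of this section $G$ is one of these two models. We identify $K^*$ with the functionals on $\mathfrak g_1$ that vanish on $V\oplus W'$.

**Lemma 4.1.** *For $\lambda\in K^*$ and $f\in\mathcal S(G)$,*
$$\operatorname{tr}\pi_\lambda(f)=\int_Ke^{i\lambda(y)}\gamma(y)\left(\int_{\mathfrak g'}f(y+w)e^{i\Phi(y,w)}\,dw\right)dy,$$
*and the outer integral converges absolutely. For $y\ne0$, the function $\gamma$ is continuous and nowhere zero, and $\Phi$ is continuous and real, with*
$$\Phi(\varepsilon y,\delta_\varepsilon w)=\varepsilon^s\Phi(y,w)\qquad(\varepsilon>0).$$

*Proof.* In Case I, insert (4.1) into (3.1) and use Fourier inversion in $(x,y')$. Then $\gamma$ is a positive constant and $\Phi(y,tZ)=t$.

In Case II, the function $\iint f(y+w+tZ)e^{i(t+x\cdot w)}dw\,dt$ is Schwartz in $(x,y)$. So in (3.1) we may integrate in $x$ before $y$. For $y\ne0$, Fresnel's formula gives the result with
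$$\gamma(y)=c\,e^{i\pi\operatorname{sgn}(\beta_y)/4}|\det\beta_y|^{-1/2},\qquad \Phi(y,w+tZ)=t-\tfrac12\beta_y^{-1}(w,w).$$
Here $c>0$, and $\beta_y^{-1}$ is the dual form on $\mathfrak g_2=V^*$. The homogeneity holds because $\beta_y$ is linear in $y$. ∎

**Lemma 4.2.** *If $L\in\mathcal U_m$ is Rockland, some real $\lambda$ is regular.*

*Proof.* We claim that $\mathcal R=(LL^*)^{2s}+Z^{4m}\in\mathcal U_{4ms}$ is Rockland. Let $\sigma$ be nontrivial and irreducible. If $\sigma(Z)=i\tau\ne0$, then $\sigma(\mathcal R)\ge\tau^{4m}$. Otherwise $\sigma$ factors through $G/\exp\mathbb RZ$, which has step at most two. On that group $L^*$ is Rockland, by (F1) and (F3), or trivially in the abelian case. So $\sigma(\mathcal R)$ is again injective.

Fix $y\in K\setminus\{0\}$. There is $\Omega\in\mathcal U_4$ such that $\pi_\lambda(\Omega)$ is a scalar whose modulus tends to infinity with $|\lambda(y)|$. In Case I take $\Omega=y^4$. In Case II choose a quadratic expression $\Omega_0$ in elements of $\mathfrak g_2$ with $\pi(\Omega_0)=\frac12\beta_y(x,x)$, and take $\Omega=yZ+\Omega_0$. By (4.3), $\pi_\lambda(\Omega)=-\lambda(y)$.

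If $v\in\mathcal S$ and $\pi_\lambda(L^*)v=0$, then $\pi_\lambda(\mathcal R)v=v$. Applying (F1) to $\mathcal R$ and $\Omega^{ms}$ gives $|\pi_\lambda(\Omega)|^{ms}\|v\|\le C\|v\|$. Hence $v=0$ when $|\lambda(y)|$ is large. ∎

### 4.2. The existence theorem

**Theorem 4.3.** *Let $L\in\mathcal U_m$ be Rockland, with symbol $p$. Suppose that $\kappa_p(y_0)\ne0$ for some $y_0\in K\setminus\{0\}$. Then $\pi_\lambda(L)$ has a nonzero kernel in $L^2$ for some $\lambda\in\mathfrak g_1^*\otimes\mathbb C$.*

*Proof.* Suppose not. Choose $\xi\in\mathfrak g_1^*$ with $\xi(y_0)\ne0$ and $\xi(\kappa_p(y_0))\ne0$. By Lemma 4.2, Proposition 3.3 applies. The sum in (3.6) is always empty, so $T\equiv0$.

For $y\in K\setminus\{0\}$ put
$$J(y)=\int_0^\infty\!\!\int_{\mathfrak g'}\phi_r(y+w)e^{i\Phi(y,w)}dw\,dr=\int_0^\infty r^{-N}\!\int_{\mathfrak g'}\phi(y/r+w)e^{i\Phi(y,\delta_rw)}dw\,dr.$$
Since $\phi$ is Schwartz and $N\ge2$, the last integrand has an integrable majorant, locally uniformly in $y\neq0$. So $J$ is continuous.

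Given $\theta\in C_c^\infty(K\setminus\{0\})$, choose $\chi\in\mathcal S(K^*)$ with $\int\chi(\lambda)e^{i\lambda(y)}d\lambda=\theta(y)$. By (3.4), Lemma 4.1 and Fubini's theorem,
$$0=\int_{K^*}\chi(\lambda)T(\lambda)\,d\lambda=\int_K\theta(y)\,(i\xi(y))^n\,\gamma(y)\,J(y)\,dy.$$
Hence $J(y)=0$ whenever $\xi(y)\ne0$. In particular $J(\varepsilon y_0)=0$ for all $\varepsilon>0$.

On the other hand, replacing $r$ by $\varepsilon r$ gives
$$\varepsilon^{N-1}J(\varepsilon y_0)=\int_0^\infty r^{-N}\int_{\mathfrak g'}\phi(y_0/r+w)\,e^{i\varepsilon^s\Phi(y_0,\delta_rw)}\,dw\,dr.$$
By dominated convergence and (3.3), this tends to $\xi(\kappa_p(y_0))\neq0$ as $\varepsilon\to0$. This is a contradiction. ∎

## 5. Proof of Theorems A and B

We pass from eigenvalues to non-analytic solutions by the classical superposition of dilates; see [4, 11].

**Proposition 5.1.** *Let $G$ be a model of step $s$ from §4.1, and let $L\in\mathcal U_m$. Suppose that $L$ is not Rockland, or that it satisfies the hypotheses of Theorem 4.3. Then there are a smooth solution of $LU=0$ near the identity $e$, and $X\in\mathfrak g$, such that $|X^jU(e)|\ge(sj)!$ for all $j$.*

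*Proof.* Under the hypotheses of Theorem 4.3, take $\lambda$ and $0\ne v\in L^2$ with $\pi_\lambda(L)v=0$. Choose $v'\in\mathcal S$ with $\langle v,v'\rangle=1$, and put
$$u(g)=e^{i\lambda(g)}\langle v,\pi(g^{-1})v'\rangle.$$
This function is smooth and satisfies $Lu=0$ and $u(\exp tZ)=e^{it}$. Each right-invariant derivative of $u$ is $O(e^{|\operatorname{Im}\lambda(g)|})$. Therefore
$$U(g)=\int_0^\infty u(\delta_rg)e^{-r}\,dr$$
is smooth where $|\operatorname{Im}\lambda(g)|<1$. By homogeneity $LU=0$, and
$$|Z^jU(e)|=\int_0^\infty r^{sj}e^{-r}dr=(sj)!.$$

If $L$ is not Rockland, take a nontrivial irreducible $\sigma$ and a smooth unit vector $v$ with $\sigma(L)v=0$. Let $k$ be maximal with $\sigma(\mathfrak g_k)\ne0$. By Schur's lemma there is $X\in\mathfrak g_k$ with $\sigma(X)=i$. All right-invariant derivatives of $u(g)=\langle\sigma(g)v,v\rangle$ are bounded. So $U(g)=\int_0^\infty u(\delta_{r^s}g)e^{-r}dr$ is a smooth solution, and $|X^jU(e)|=(skj)!$. ∎

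Now let $G$ be as in Theorem A. A solution on a model quotient pulls back to a solution on $G$, with the same derivatives along a lift of $X$. The lower bound $(sj)!$ excludes every Gevrey class of order less than $s$. So it suffices, when $p=p_L$ is elliptic, to find a model and $y_0\in K\setminus\{0\}$ with $\kappa_p(y_0)\ne0$.

* If $m=2$ or $N=2$, any model and any $y_0$ will do, by Lemma 2.1(1). If the step-two quotient is Métivier, we are in Case II and $s=3$.
* For general $m$, fix a model and $y_0$. By Lemma 2.1(2), the elliptic $p$ with $\kappa_p(y_0)=0$ form a nowhere dense set of homogeneous polynomials of degree $m$. Its preimage under the linear surjection $L\mapsto p_L$ is nowhere dense.
* If $\dim\mathfrak g_2\ge N$, first choose $y_0\neq0$ with $\kappa_p(y_0)\ne0$. Since $\dim[y_0,\mathfrak g_1]\le N-1$, some nonzero $\mu\in\mathfrak g_2^*$ annihilates $[y_0,\mathfrak g_1]$. Case I for this $\mu$ has $y_0\in K$.

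The "if" part of the last statement of Theorem A is Métivier's theorem [16], together with analytic elliptic regularity in the abelian case. This proves Theorems A and B. ∎

## 6. Proof of Theorem C

### Step 1. The group

Let $\mathfrak g$ have basis $X_1,\dots,X_d$ and $Y_\alpha$, for $\alpha\in\mathbb N^d$ with $|\alpha|\le\nu$. The only nonzero brackets are $[X_j,Y_\alpha]=Y_{\alpha+e_j}$ for $|\alpha|<\nu$. This algebra is stratified, with $V=\operatorname{span}(X_j)$, $W=\mathbb RY_0$ and $N=d+1$.

Put $\ell(Y_\alpha)=\partial^\alpha P(0)$. By Taylor's formula, $\ell_x(Y_\alpha)=\partial^\alpha P(x)$. Condition (S) holds because $P_\nu\ne0$ and no nonzero directional derivative annihilates $P$.

Take $L=-\sum X_j^2-Y_0^2$, and define $\xi$ by $\xi|_V=0$ and $\xi(Y_0)=-1$. Then
$$\pi_{z\xi}(L)=-\Delta+(P-z)^2.$$
This operator has a globally hypoelliptic symbol, so its $L^2$ kernel lies in $\mathcal S$ [20, §25].

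The operator $L=L^*$ is positive and Rockland. By (F2) and Lemma 3.1, for real $\lambda$ the operator $\pi_\lambda(L)$ is essentially self-adjoint and its semigroup tends to $0$. It therefore has no $L^2$ kernel, and Proposition 3.3 applies.

We use that proposition with $\lambda=0$ and $n\ge\max(2q,2d)$. The $z_k$ are then the eigenvalues counted by $\mathcal N$, with the usual multiplicities of the pencil. None of them is real.

For $f\in\mathcal S(G)$, let $a_f$ be the Fourier transform of $f|_{\mathfrak a}$, a Schwartz function. Formula (3.1) reads
$$\operatorname{tr}\pi_{z\xi}(f_r)=r^{-d}\int_{\mathbb R^d}a_f\Bigl(r(P(x)-z),\ \bigl(r^{1+|\alpha|}\partial^\alpha P(x)\bigr)_{\alpha\ne0}\Bigr)dx.\tag{6.1}$$

### Step 2. The upper bound

This bound is in [2]; we include a proof. Let $A=-\Delta+P^2$. By (F2) and (6.1), for $r\le1$,
$$\operatorname{tr}e^{-r^2A}\le Cr^{-d}\int\langle rP(x)\rangle^{-d}dx\le Cr^{-\rho}.$$
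So the $j$-th singular value of $A^{-1/2}$ is $O(j^{-1/\rho})$.

The operator $PA^{-1/2}$ is bounded, and we have $B_1=-2A^{-1/2}(PA^{-1/2})^*$ and $B_2=A^{-1}$. The injective map $\Lambda=\operatorname{diag}(I,A^{-1/2})$ satisfies $\Lambda\mathcal D=\widetilde{\mathcal D}\Lambda$, where
$$\widetilde{\mathcal D}=\begin{pmatrix}-B_1&-A^{-1/2}\\A^{-1/2}&0\end{pmatrix}.$$
So $\Lambda$ embeds the generalized eigenspaces of $\mathcal D$ in those of $\widetilde{\mathcal D}$. The singular values of $\widetilde{\mathcal D}$ are $O(j^{-1/\rho})$. By Weyl's product inequality [21], so are its eigenvalues. Hence $\mathcal N(R)\le CR^\rho$.

### Step 3. The scaling limit of the trace

For $R\ge1$ and $t\in\mathbb R$ put
$$T_R(t)=R^{n+1-\rho}\,T(Rt\xi)=-n!\,R^{-\rho}\sum_k(z_k/R-t)^{-n-1}.\tag{6.2}$$
Let $\chi\in\mathcal S(\mathbb R)$. In (3.4) and (6.1), replace $r$ by $r/R$ and $x$ by $R^{1/\nu}x$. This gives
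$$\int\chi\,T_R\,dt=\int_0^\infty r^{-d}\int_{\mathbb R^d}I_R(r,x)\,dx\,dr,\qquad I_R=\int\chi(t)\,\partial_t^n\bigl[a_\phi\bigl(r(P^R(x)-t),w_R\bigr)\bigr]dt.$$
Here, pointwise as $R\to\infty$,
$$P^R(x):=R^{-1}P(R^{1/\nu}x)\to P_\nu(x),\qquad w_R:=\bigl((r/R)^{1+|\alpha|}(\partial^\alpha P)(R^{1/\nu}x)\bigr)_{\alpha\ne0}\to0.$$
Also $\langle P^R(x)\rangle\ge c\langle x\rangle^\nu$, uniformly in $R\ge1$.

For $r\le1$, Peetre's inequality gives
$$|I_R|\le Cr^n\langle rP^R(x)\rangle^{-d}\le Cr^{n-d}\langle x\rangle^{-\nu d}.$$
For $r\ge1$, we first move the derivatives onto $\chi$ and obtain
$$|I_R|\le C\int|\chi^{(n)}(t)|\,\langle r(P^R(x)-t)\rangle^{-d-2}dt\le Cr^{-1}\langle x\rangle^{-\nu d}.$$
Both bounds are integrable against $r^{-d}dx\,dr$. Thus $T_R$ converges in $\mathcal S'(\mathbb R)$ to a distribution $T_\infty$, obtained by replacing $(P^R,w_R)$ with $(P_\nu,0)$.

Since $T_{cR}(t)=c^{n+1-\rho}T_R(ct)$ for $c>0$, the limit is homogeneous of degree $\rho-n-1<0$.

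### Step 4. The limit is nonzero

Choose $\chi$ so that $\theta(y)=\int\chi(t)e^{-ity}dt$ is a nonzero, nonnegative function in $C_c^\infty(0,\infty)$. Since $a_\phi(t,0)=\int\phi^\flat(yY_0)e^{ity}dy$, we have
$$I_\infty(r,x)=r^{-1}\int\theta(y)(-iy)^n\phi^\flat(yY_0/r)\,e^{iyP_\nu(x)}\,dy.$$

The image of Lebesgue measure under $P_\nu$ is $c\,t_+^{d/\nu-1}dt$ with $c>0$. On $y>0$ its Fourier transform is $c'y^{-d/\nu}$ with $c'\ne0$. Integrate first in $x$, and then in $r$ using (3.3). The result is
$$\langle T_\infty,\chi\rangle=c'\int_0^\infty\theta(y)(-iy)^ny^{-d/\nu}\,\xi(\kappa_p(yY_0))\,dy.$$
Here $p(\eta)=|\eta|^2$. By (2.3), $\xi(\kappa_p(yY_0))$ is a nonzero constant times $y^{-d}$. Hence $T_\infty\ne0$.

### Step 5. The lower bound

Suppose that $\mathcal N(R)=o(R^\rho)$ along some sequence $R\to\infty$. We examine (6.2) on the interval $|t|<1/2$, splitting the sum at $|z_k|=R$.

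For nonreal $\zeta$ with $|\zeta|\le1$ we have
$$-n!(\zeta-t)^{-n-1}=\partial_t^{n+1}\log(\zeta-t).$$
The principal logarithms $\log(\zeta-t)$ are uniformly bounded in $L^1(-\frac12,\frac12)$. So the terms with $|z_k|\le R$ contribute $O(R^{-\rho}\mathcal N(R))$ against each test function. This tends to $0$ along the sequence.

The remaining terms are bounded pointwise by
$$CR^{-\rho}\sum_{j\ge0}2^{-j(n+1)}\mathcal N(2^{j+1}R)\le C',$$
by Step 2 and $n+1>\rho$.

Thus $T_\infty$ is a bounded function near $0$. A homogeneous distribution of negative degree that is bounded near $0$ vanishes identically. This contradicts Step 4. Therefore $\liminf_{R\to\infty}R^{-\rho}\mathcal N(R)>0$, and Theorem C is proved. ∎

**Remark.** The expansions in [2, 13] examine the trace on the side $t<0$, where the leading term vanishes for odd $d$. Step 4 detects the contribution from $t\ge0$, where the symbol of the pencil has real zeros. This is why the parity of $d$ plays no role here.
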